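\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\cdim}{\operatorname{cdim}}
\newcommand{\di}{\partial_{\infty}}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subset}

\begin{document}

\title{Actions of a hyperbolic group on products of quasi-trees
and dimension of its boundary at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
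\maketitle

\begin{abstract}
We show that every infinite hyperbolic group $G$ acts on a product of
$\dim\di G+1$ quasi-trees so that the orbit maps are quasi-isometric
embeddings. The number of factors is optimal for every $G$, and residual
finiteness is not assumed. More generally, we obtain an equivariant form
of Buyalo's estimate $\asdim X\le\cdim\di X+1$ for a class of actions on
hyperbolic graphs that includes those of mapping class groups on curve graphs.
\end{abstract}

\section{Introduction}

Buyalo \cite{Bu1} introduced the capacity dimension, $\cdim$, and proved that
$\asdim X\le\cdim\di X+1$ for a visual hyperbolic space $X$. There is a
geometric reason behind this inequality: $X$ embeds quasi-isometrically into
a product of $\cdim\di X+1$ trees \cite{Bu2}. For a hyperbolic group $G$, one has
\begin{equation}\label{eq:BL}
 \cdim\di G=\dim\di G,\qquad \asdim G=\dim\di G+1
\end{equation}
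by Buyalo and Lebedeva \cite{BL}, and the trees can be taken to be binary \cite{BDS}.

These embeddings do not respect the group action. With trees as factors
they cannot, since there are infinite hyperbolic groups with Kazhdan's
property (T). This obstruction disappears for {\em quasi-trees}, that is,
connected graphs quasi-isometric to trees, with no assumption of local finiteness.
Our main result is that with quasi-trees as factors the embedding can always be
made equivariant, without increasing the number of factors.

\begin{thm}\label{thm:main}
Let $G$ be an infinite hyperbolic group, and $n=\dim\di G+1$. Then $G$ acts
isometrically on quasi-trees $Y_1,\dots,Y_n$ in such a way that the orbit maps
$$G\to Y_1\times\dots\times Y_n$$
of the diagonal action are quasi-isometric embeddings. There is no metrically
proper isometric action of $G$ on a product of fewer than $n$ quasi-trees.
\end{thm}

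Each $Y_i$ is a Cayley graph of $G$ with respect to a possibly infinite
generating set. As an example, the hyperbolic Kazhdan groups with
one-dimensional boundary, such as the random groups of \cite{Zu}, act properly
on a product of two quasi-trees.

Following Bestvina, Bromberg and Fujiwara \cite{BBF2}, a finitely generated
group has {\em property (QT)} if it acts on a finite product of quasi-trees
with quasi-isometrically embedded orbits. They proved (QT) for mapping class
groups and for {\em residually finite} hyperbolic groups. Their argument
passes to a subgroup of finite index in order to split a family of axes into
subfamilies with small overlaps, and then applies the projection complexes of
\cite{BBF1}. It leaves open the case of a general hyperbolic group, and it does not
bound the number of factors in terms of a dimension. Theorem~\ref{thm:main}
settles both points.

The proof works for all {\em tight} actions on hyperbolic graphs, see
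Sect.~\ref{subsect:tight}. Tightness is essentially the finiteness property of
geodesics that Bowditch \cite{Bo1} established in curve graphs and that Bell and
Fujiwara \cite{BF} used to bound the asymptotic dimension. In all statements
below, the group acts on each factor of the product.

\begin{thm}\label{thm:general}
Let a group $G$ act tightly on a hyperbolic graph $X$. Then $X$ admits a
$G$-equivariant quasi-isometric embedding into a finite product of quasi-trees.
If the action is cobounded and $\di X$ has at least two points, then
$\cdim\di X+1$ factors suffice.
\end{thm}

\begin{cor}\label{cor:curve}
Let $S$ be an orientable surface of genus $g$ with $p$ punctures, $3g-3+p\ge2$.
The curve graph of $S$ embeds quasi-isometrically into a product of $4g+p-3$
quasi-trees, equivariantly with respect to the whole mapping class group.
\end{cor}

\begin{cor}\label{cor:rel}
A finitely generated relatively hyperbolic group has a diagonal action on a finite
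product of quasi-trees with quasi-isometrically embedded orbits if and only if
each of its peripheral subgroups has one.
\end{cor}

Nonequivariant embeddings into products of trees were found in these two
settings by Hume \cite{Hu} and by Mackay and Sisto \cite{MS}. Property (QT) for
relatively hyperbolic groups was obtained in \cite{HNY} under residual
finiteness and separability assumptions. That a single Cayley graph which is a
quasi-tree can carry a nonelementary acylindrical action is known for all
acylindrically hyperbolic groups \cite{Ba}.

Our quasi-trees come from {\em barriers}. A barrier assigns to each vertex $v$
a subset of $X$ that separates the ends of every geodesic through $v$. Collapsing
the geodesics from $v$ to this subset, for all $v$, always produces a quasi-tree.
The translates of a barrier may overlap arbitrarily, and this is why no subgroup of
finite index is needed. What has to be arranged is that no long geodesic is
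collapsed in all $n$ quasi-trees. We measure the dimension of the set of geodesics
collapsed by the barriers constructed so far, and we show that one more barrier
lowers it by one.

Sect.~\ref{sect:prelim} contains the facts about colorings, visual metrics and the
capacity dimension that we use. Tight actions are treated in Sect.~\ref{sect:tight},
and barriers in Sect.~\ref{sect:barriers}. The inductive step, which is the main
part of the argument, is carried out in Sect.~\ref{sect:rank}. The results stated above are
deduced in Sect.~\ref{sect:proofs}.

\section{Preliminaries}\label{sect:prelim}

For a subset $E$ of a metric space $Z$, let $B_r(E)$ be the set of points at
distance $\le r$ from some point of $E$. We give $Z\times Z$ the maximum metric.
For $P\sub Z\times Z$ and $A\sub Z$ we put
$$P[A]=\{y:(x,y)\in P\text{ for some }x\in A\},\qquad
  P^*=\{(y,x):(x,y)\in P\},$$
and $P[x]=P[\{x\}]$. The set $P$ is {\em symmetric} if $P^*=P$.

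\subsection{Chains and colorings}

An {\em $r$-chain} is a finite sequence of points with steps of length $\le r$.
The {\em $r$-components} of a set are the classes of its points joined by
$r$-chains in the set. Let $0<r\le s$. A set $E$ is {\em $(r,s)$-small} if every
$r$-chain in $E$ has diameter $\le s$. It has {\em type $(k;r,s)$} if it is a union of
$k$ sets, possibly empty, that are $(r,s)$-small. We refer to these sets as colors.
Type $(0;r,s)$ means that $E$ is empty.

The type is preserved when we pass to a subset, decrease $r$, or increase $k$ or $s$.
By the triangle inequality,
\begin{equation}\label{eq:thick}
 \text{if $E$ has type $(k;r,s)$, then $B_{r/4}(E)$ has type $(k;r/2,2s)$.}
\end{equation}
The next lemma is a form of the usual argument behind finite union theorems and
nested sequences of coverings, cf.\ \cite{BD}, \cite{LS}, \cite[Sect.~4]{Bu1}.

\begin{lem}\label{lem:chain}
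Let $0<r_j\le s_j$ for $1\le j\le L$, and $s_{j+1}\le r_j/6$ for $j<L$.
\begin{itemize}
\item[(i)] Assume that each $E_j$ is $(r_j,s_j)$-small. Consider a finite sequence in
$\bigcup_jE_j$ such that, for each $j$, every step with an end point in $E_j$ has
length $\le r_j/4$. Then its diameter is at most $3s_1$.
\item[(ii)] If each $E_j$ has type $(k;r_j,s_j)$, then $\bigcup_jE_j$ has type
$(k;r_L/4,3s_1)$.
\end{itemize}
\end{lem}

\begin{proof}
We prove (i) by induction on $L$, the case $L=1$ being clear. Every run of consecutive
terms outside $E_1$ has diameter at most $3s_2\le r_1/2$. Hence we can assume that some terms
lie in $E_1$. These terms form an $r_1$-chain, and all the others are within $3r_1/4$
of them. The diameter is thus at most $s_1+3r_1/2\le3s_1$. To get (ii), apply (i)
to each color.
\end{proof}

\subsection{Hyperbolic graphs}\label{subsect:hyp}

Throughout, $X$ is a connected hyperbolic graph, which we identify with its vertex
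set, and a group $G$ acts on $X$ by automorphisms. We write $|xy|$ for the distance
and $(x|y)_v=\frac12(|vx|+|vy|-|xy|)$ for the Gromov product. We fix an integer
$\de\ge1$ such that the {\em $\de$-inequality}
$$(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\de$$
holds for all vertices. Equivalently,
\begin{equation}\label{eq:four}
 |uv|+|xy|\le\max\{|xv|+|yu|,\,|xu|+|yv|\}+2\de.
\end{equation}
We have $|(x|y)_u-(x|y)_v|\le|uv|$, and more precisely
\begin{equation}\label{eq:base}
 (x|y)_v=(x|y)_u+|uv|-(v|x)_u-(v|y)_u.
\end{equation}

Fix $a>1$ with $a^{4\de}\le5/4$. For $x\ne y$, let $\rho_v(x,y)$ be the infimum of
$\sum_ia^{-(x_{i-1}|x_i)_v}$ over all finite sequences of vertices from $x$ to $y$,
and let $\rho_v(x,x)=0$. The chain estimate in the construction of visual metrics,
see \cite[III.H.3.21]{BH}, uses only the $\de$-inequality. It shows that $\rho_v$ is a
metric on $X$ with
\begin{equation}\label{eq:visual}
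 \tfrac12a^{-(x|y)_v}\le\rho_v(x,y)\le a^{-(x|y)_v}\qquad\text{for }x\ne y.
\end{equation}
The family of these metrics is $G$-equivariant, and
\begin{equation}\label{eq:move}
 \rho_u\le a^{|uv|}\rho_v.
\end{equation}
The same construction gives a visual metric with parameter $a$ on $\di X$.

\subsection{Capacity dimension}

A metric space $Z$ satisfies $\cdim Z\le n-1$ if and only if, for some $\la>0$, it has
type $(n;\la s,s)$ for all sufficiently small $s$. This is the definition by colored
coverings from \cite[Sect.~3]{Bu1}, after shrinking or enlarging the members of the
coverings. The number $\cdim\di X$ is the same for all visual metrics
\cite[Theorem~4.1]{Bu1}. We use it only through the following condition.
\begin{itemize}
\item[$(C_n)$] There is $\la\in(0,1)$ such that $(X,\rho_v)$ has type $(n;\la s,s)$
for all $v\in X$ and all $s>0$.
\end{itemize}
Since $\rho_v\le1$, it suffices to check this for $s$ below a bound independent of $v$.

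\begin{lem}\label{lem:cdim}
Assume that the action is cobounded, $\di X$ has at least two points, and
$\cdim\di X\le n-1$. Then $(C_n)$ holds.
\end{lem}

\begin{proof}
By coboundedness and \eqref{eq:move}, it suffices to consider one vertex $v$.
Translating a fixed pair of distinct boundary points, we find for each $x\in X$
two boundary points whose Gromov product at $x$ is uniformly bounded. For one of them,
say $\xi(x)$, the product $(v|\xi(x))_x$ is uniformly bounded too. So
$(x|\xi(x))_v\ge|vx|-D$ with $D$ independent of $x$. Let $d$ be a visual metric on $\di X$
with base point $v$ and parameter $a$. The $\de$-inequality gives a constant $C\ge2$ with
$$d(\xi(x),\xi(y))\le C\rho_v(x,y),\qquad
  \rho_v(x,y)\le C\bigl(d(\xi(x),\xi(y))+a^{-|vx|}+a^{-|vy|}\bigr).$$
Suppose that $\di X$ has type $(n;\la s,s)$, and give $x$ a color of $\xi(x)$. By \eqref{eq:visual}, a vertex
$x$ with $a^{-|vx|}>s$ is at $\rho_v$-distance $>s/2$ from all other vertices, so it
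occurs in no nonconstant $(\la s/C)$-chain. It follows that $X$ has type
$(n;\la s/C,3Cs)$.
\end{proof}

\section{Tight actions}\label{sect:tight}

\subsection{Definition and examples}\label{subsect:tight}

We say that the action of $G$ on $X$ is {\em tight} if there is a $G$-invariant
family $\cL$ of geodesic segments, containing one between any two vertices, such that
the following holds.
\begin{itemize}
\item[(T1)] For every $r$ there are $R_r$, $N_r$ with this property. If
$|vx|,|vy|\ge R_r$, then the geodesics of $\cL$ that go from $B_r(x)$ to $B_r(y)$
contain altogether at most $N_r$ vertices of $B_r(v)$.
\item[(T2)] There are integers $d_0\ge0$ and $M$ such that the stabilizer of every
ordered pair of vertices at distance $d_0$ has at most $M$ elements.
\end{itemize}
The balls in (T1) are taken in the graph metric.

\begin{lem}\label{lem:examples}
The following actions are tight:
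\begin{itemize}
\item[(i)] any action with vertex stabilizers of bounded order on a hyperbolic graph of
bounded degree;
\item[(ii)] the action of the mapping class group on the curve graph, if $3g-3+p\ge2$;
\item[(iii)] the action of a finitely generated relatively hyperbolic group on its
coned-off Cayley graph.
\end{itemize}
\end{lem}

\begin{proof}
(i) Take all geodesics and $d_0=0$.

(ii) The curve graph is hyperbolic \cite{MM}. Let $\cL$ consist of the tight geodesics,
and fix $\ga\in\cL$ from $x$ to $y$. There is $\kappa$, independent of $r$, such that all
geodesics from $B_r(x)$ to $B_r(y)$ lie in $B_\kappa(\ga)$ away from their ends. By
\cite[Theorem~1.2]{Bo1}, see also \cite[Sect.~6]{We}, those which are tight meet
$B_\kappa(w)$ in a uniformly bounded number of vertices, for every $w\in\ga$ whose
distance from $x$ and $y$ exceeds $r$ by a suitable constant. For large $R_r$, at most
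$2r+2\kappa+1$ such balls cover the vertices counted in (T1). Two curves at distance $3$
fill the surface, so their common stabilizer is finite. Finite subgroups have bounded
order, and (T2) holds with $d_0=3$.

(iii) This graph is hyperbolic, it has finitely many orbits of edges and finite edge
stabilizers, and each edge lies in only finitely many circuits of any given length
\cite{Bo2}. Take all geodesics and $d_0=1$. Let $\ga$ be a geodesic from $x$ to $y$.
Every geodesic $\ga'$ from $B_r(x)$ to $B_r(y)$ lies in $B_h(\ga)$ for an integer
$h=h(r,\de)$. Let $u\in\ga'\cap B_r(v)$ be a vertex not on $\ga$. If $R_r$ is large, we
can follow $\ga'$ from $u$ for $h+1$ steps in either direction, and then take a shortest
path to $\ga$. The two resulting paths have only $u$ in common. Make them simple and
stop them at their first vertices on $\ga$. Together with a nondegenerate segment of
$\ga$, they form a circuit through $u$ of length at most $8h+4$. It contains one of a
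bounded number of edges of $\ga$ near $v$, so the number of possible $u$ is bounded.
\end{proof}

\subsection{Frames}

Tightness is used only to obtain the following system of local charts, on which $G$
acts freely. We call them {\em frames}. In a Cayley graph one may think of a frame
simply as a vertex, whose domain consists of the pairs joined by a geodesic passing
nearby.

\begin{lem}\label{lem:frames}
For a tight action there are a free $G$-set $F$, equivariant maps $f\mapsto v_f\in X$
and $f\mapsto D_f\sub X\times X$ defined on $F$, and integers $R>5\de$, $N\ge1$, such
that the following holds with $c=a^{-R}/4$.
\begin{itemize}
\item[(F1)] If $(x,y)\in D_f$, then $(x|y)_{v_f}\le2\de$.
\item[(F2)] If $v$ lies on a geodesic from $x$ to $y$ and $|vx|,|vy|\ge R$, then there
is $f$ with $|vv_f|\le2\de$ such that $D_f$ contains all pairs within $\rho_v$-distance
$c$ of $(x,y)$.
\item[(F3)] If $P\sub X\times X$ has $\rho_v$-diameter $\le c$, then at most $N$ frames $f$
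satisfy $|vv_f|\le100\de$ and $D_f\cap P\ne\emptyset$.
\end{itemize}
\end{lem}

\begin{proof}
Take one copy of $G$ for each orbit of ordered pairs $(u,w)$ with $|uw|=d_0$, and let $F$
be their disjoint union. It maps equivariantly onto the set of such pairs, with fibers of
size $\le M$. Put $r=410\de+d_0$, and take an integer $R>R_r+100\de+d_0$. If $f$ maps
to $(u,w)$, we put $v_f=u$. We let $(x,y)\in D_f$ if there is a geodesic of $\cL$ of length $2R$,
with midpoint $u$ and passing through $w$, whose ends $z,z'$ satisfy
$$(x|z)_u\ge R-3\de,\qquad (y|z')_u\ge R-3\de.$$
Since $(z|z')_u=0$, two applications of the $\de$-inequality give (F1).

Note that $\rho_v(x,\tilde x)\le c$ implies $x=\tilde x$ or $(x|\tilde x)_v\ge R$.
For (F2), let $z,z'$ be the vertices of the given geodesic at distance $R$ from $v$
towards $x$ and $y$. Join them by a geodesic of $\cL$. Its midpoint $u$ satisfies
$(u|v)_z\ge R-\de$, that is, $|uv|\le2\de$. Choose $w$ on it with $|uw|=d_0$, and $f$
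over $(u,w)$. If $\rho_v(x,\tilde x)\le c$, then $(\tilde x|z)_v\ge R-\de$, and so
$(\tilde x|z)_u\ge R-3\de$. The same applies at the other end.

For (F3), consider two of the frames in question, with pairs
$(x,y),(\tilde x,\tilde y)\in P$ and corresponding geodesics with ends $z,z'$ and
$\tilde z,\tilde z'$. Both $(x|z)_v$ and $(\tilde x|\tilde z)_v$ are at least $R-103\de$,
hence $(z|\tilde z)_v\ge R-105\de$. As $|vz|,|v\tilde z|\le R+100\de$, we get
$|z\tilde z|\le410\de$, and similarly $|z'\tilde z'|\le410\de$. Moreover,
$|vz|,|vz'|\ge R_r$, and the two vertices of each frame lie in $B_r(v)$. By (T1)
there are at most $MN_r^2$ frames.
\end{proof}

The next argument is essentially that of \cite{BF}.

\begin{lem}\label{lem:finite}
If the action is tight, then $(C_N)$ holds.
\end{lem}

\begin{proof}
Fix $v$ and an integer $t\ge R$. For each $y$ with $|vy|\ge t+R$, take the vertex $w(y)$ at
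distance $t$ from $v$ on a geodesic from $v$ to $y$, and a frame $f(y)$ given by (F2) at
$w(y)$. Partition these vertices according to $f(y)$. Since
$(y|v_{f(y)})_v\ge t-2\de$, each class has $\rho_v$-diameter at most $a^{3\de-t}$.
Each remaining vertex is at distance $>ca^{-t}$ from all other vertices, and we make it a class
by itself.

If $\rho_v(y,\tilde y)\le ca^{-t}$ and $y\ne\tilde y$, then $(y|\tilde y)_v\ge t$, and so
$|w(y)w(\tilde y)|\le4\de$. Thus by \eqref{eq:move} and (F3), a set of diameter
$\le ca^{-t}$ meets at most $N$ classes. A covering with these two properties can be
replaced by an $N$-colored one whose mesh and separation are comparable to $a^{-t}$, with
constants depending only on $N$ and $a^{3\de}/c$; see \cite[Proposition~2.5]{LS} and
\cite[Proposition~1]{JL}.
\end{proof}

\section{Barriers and quasi-trees}\label{sect:barriers}

\subsection{The quasi-tree of a barrier}

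A {\em barrier} is a symmetric $G$-invariant set $W\sub X\times X$ with the following
property: whenever $v$ lies on a geodesic between $x$ and $y$, every edge path from $x$
to $y$ contains a vertex of $W[v]$.

Let $Y_W$ be the graph obtained from $X$ by joining two distinct vertices by an edge
whenever both lie on one geodesic between the points of a pair from $W$. The group
$G$ acts on $Y_W$. We denote the distance in $Y_W$ by $d_W$, so that $d_W(x,y)\le|xy|$.

\begin{lem}\label{lem:quasitree}
The graph $Y_W$ is a quasi-tree. If $v$ lies on a geodesic of $X$ from $x$ to $y$, then
\begin{equation}\label{eq:add}
 d_W(x,v)+d_W(v,y)\le d_W(x,y)+4.
\end{equation}
\end{lem}

\begin{proof}
Take an edge path $\ga$ in $Y_W$ from $x$ to $y$. Each of its edges can be replaced by
a geodesic of $X$ all of whose vertices are within $d_W$-distance $1$ of the ends of
the edge. The resulting path of $X$ contains a vertex $z\in W[v]$, and $d_W(v,z)\le1$.
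Thus $\ga$ has a vertex within $d_W$-distance $2$ of $v$. Taking $\ga$ to be a geodesic of
$Y_W$, we obtain \eqref{eq:add}.

Given $x$ and $y$, we can choose $v$ on a geodesic of $X$ between them so that
$d_W(x,v)$ differs from $d_W(x,y)/2$ by at most $1/2$. By the above, $v$ is within $5$
of the midpoint of a geodesic of $Y_W$ from $x$ to $y$, and every path from $x$ to $y$
passes within $7$ of this midpoint. With a larger constant, the same follows when $x,y$
are interior points of edges. This is Manning's bottleneck property, which characterizes
the geodesic spaces quasi-isometric to trees \cite[Theorem~4.6]{Ma1}.
\end{proof}

\subsection{Rank of a family of barriers}

Let $\cW$ be a finite, possibly empty, family of barriers. For $v\in X$ and $r>0$, we let
$K(v,r)=K_\cW(v,r)$ be the set of pairs $(x,y)$ such that
\begin{itemize}
\item $(x|y)_v\le2\de$ and $|vx|,|vy|\ge1/r$;
\item for each $W\in\cW$, some pair from $W$ is within $\rho_v$-distance $r$ of $(x,y)$.
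\end{itemize}
Informally, these are the long geodesics passing near $v$ that are collapsed around $v$
in every $Y_W$. The sets $K(v,r)$ are symmetric, depend equivariantly on $v$, and
shrink as $r$ decreases.

We say that $\cW$ has {\em rank $\le k$} if for every $s>0$ there is $r\in(0,s]$ such that,
for all $v\in X$ and all $A\sub X$ of $\rho_v$-diameter $\le r$,
$$K(v,r)[A]\quad\text{has type $(k;r,s)$ with respect to $\rho_v$.}$$
Under condition $(C_n)$, the empty family has rank $\le n$.

\begin{pro}\label{pro:embed}
If $\cW=\{W_1,\dots,W_n\}$ has rank $\le0$, then the diagonal map
$X\to Y_{W_1}\times\dots\times Y_{W_n}$ is a quasi-isometric embedding.
\end{pro}

\begin{proof}
There is $r>0$ such that $K(v,r)$ is empty for all $v$. Fix $H\ge\max\{3\de,1/r\}$ with
$a^{3\de-H}\le r$, and write $d_i=d_{W_i}$. We claim that, for some integer $\ell$, the inequality
$|xy|\ge\ell$ implies that $d_i(x,y)>4n$ for at least one $i$.

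Suppose that $d_i(x,y)\le4n$ for all $i$, and choose a geodesic from $x$ to $y$ in each
$Y_{W_i}$. Together they have at most $n(4n+1)$ vertices $z$. If $|xy|$ is large enough
in terms of $n$ and $H$, there is a vertex $v$ on a geodesic of $X$ from $x$ to $y$ such
that $|xv|$ differs by at least $H$ from each of the numbers $(z|y)_x$. In particular,
$|vx|,|vy|\ge H$. By the triangle inequality,
$$(z|x)_v\ge|xv|-(z|y)_x,\qquad (z|y)_v\ge(z|y)_x-|xv|.$$
Hence, for each $i$, the chosen geodesic of $Y_{W_i}$ has consecutive vertices $z,z'$ with
$(z|x)_v\ge H$ and $(z'|y)_v\ge H$. Since $(x|y)_v=0$, we have $(z|z')_v\le2\de$, and
$|zz'|\ge2H-4\de>1$. So $z,z'$ lie in this order on a geodesic of $X$ from $w$ to $w'$
for some $(w,w')\in W_i$. As $z'$ is between $z$ and $w'$, the triangle inequality gives
$$(z'|w')_v\ge|vz'|-(z|z')_v\ge H-2\de.$$
Thus $(w'|y)_v\ge H-3\de$, and similarly $(w|x)_v\ge H-3\de$. It follows that
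$(x,y)\in K(v,r)$, a contradiction. This proves the claim.

Now let $q=\lfloor|xy|/\ell\rfloor\ge1$, and cut a geodesic of $X$ from $x$ to $y$ into $q$
segments of length $\ge\ell$. By the claim and \eqref{eq:add},
$$n|xy|\ge\sum_id_i(x,y)\ge q(4n+1)-4n(q-1)\ge q.\qedhere$$
\end{proof}

\section{Lowering the rank}\label{sect:rank}

\begin{thm}\label{thm:step}
Assume that the action is tight and that $(C_n)$ holds. If a family $\cW$ of barriers has rank
$\le k$, where $k\ge1$, then there is a barrier $W$ such that $\cW\cup\{W\}$ has rank $\le k-1$.
\end{thm}

We keep these assumptions throughout the section. The notation $K(v,r)$ refers to $\cW$, the
constant $\la$ comes from $(C_n)$, and $F$, $R$, $N$, $c$ come from Lemma~\ref{lem:frames}.

\subsection{Removing one color}

We would like to remove one color from every set $K(v,r)[x]$, in such a way that the
union of the removed parts is small in $X\times X$. Smallness in both variables matters,
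because a barrier has to be symmetric. The following lemma is a quantitative analog of a
theorem of Toru\'nczyk \cite{To}, by which the dimension of all fibers of a map can be lowered
by removing one zero-dimensional set.

\begin{lem}\label{lem:remove}
Let $k\ge2$. For every $s>0$ there is $r\in(0,s]$ with the following property. For each
$v\in X$ there is an $(r,s)$-small set $U\sub X\times X$ such that $(K(v,r)\sm U)[A]$ has
type $(k-1;r,s)$ whenever $\diam A\le r$. Here all distances are taken in $\rho_v$.
\end{lem}

\begin{proof}
Put $s_1=s/6$. Recursively, let $r_i$ correspond to $s_i$ in the definition of the rank, and
put $s_{i+1}=r_i/24$. We take $r=\la r_n/16$ and write $K=K(v,r_n)$.

By $(C_n)$, the set $X$ is a union of $(8r,r_n/2)$-small sets $X_1,\dots,X_n$. We call the
$8r$-components of $X_i$ the cells of color $i$. For such a cell $Q$ we have
$\diam B_r(Q)\le r_n\le r_i$. Therefore
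$$K[B_r(Q)]=E_Q\cup E'_Q,$$
where $E_Q$ is $(r_i,s_i)$-small and $E'_Q$ has type $(k-1;r_i,s_i)$. We define
$$V_i=\bigcup_{Q\text{ of color }i}B_r(Q)\times E_Q,\qquad
  U_i=V_i\sm\bigcup_{j>i}B_r(V_j),\qquad U=\bigcup_{i=1}^nU_i.$$
Points of different sets $U_i$ are more than $r$ apart, and so are points of different
products in the same $V_i$. Thus an $r$-chain in $U$ stays in one product
$B_r(Q)\times E_Q$, and its diameter is at most $s$.

Let $A$ be nonempty with $\diam A\le r$. Then $A\sub B_r(Q)$ for some cell $Q$, say of color $i$.
Suppose that $x\in A$ and $(x,y)\in K\sm U$. Either $y\in E'_Q$, or $(x,y)\in V_i\sm U_i$.
In the second case there are $j>i$ and a cell $Q_j$ of color $j$ with $x\in B_{2r}(Q_j)$
and $y\in B_r(E_{Q_j})$. For each $j$, at most one cell can occur as $x$ runs over $A$,
since two such cells would contain points within $5r$ of each other. Hence
$$(K\sm U)[A]\sub E'_Q\cup\bigcup_{j>i}B_r(E_{Q_j}),$$
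where a term is taken to be empty if no cell occurs. The first set has type
$(k-1;r_i/2,2s_i)$. By \eqref{eq:thick}, and because $k-1\ge1$, the term with index $j$ has type
$(k-1;r_j/2,2s_j)$. By Lemma~\ref{lem:chain}(ii), the union has type $(k-1;r_n/8,6s_i)$, and so it
has type $(k-1;r,s)$. It remains to note that $K(v,r)\sub K$.
\end{proof}

\subsection{Patterns}

Several frames will compete at the same place. We therefore need a set that removes a color
at several scales simultaneously, and in both variables. We put
$$\be=2a^{48\de},\qquad \si=\frac{\la c}{4\be},\qquad L=2nN.$$

\begin{lem}\label{lem:pattern}
There are $\ep\in(0,\si]$, numbers $0<r_p\le s_p$, $1\le p\le L$, with $s_1=\si$ and
$s_{p+1}=r_p/(6\be^2)$, and an equivariant family of sets $U_f\sub X\times X$, $f\in F$, such
that the following holds with respect to $\rho_{v_f}$.
\begin{itemize}
\item[(P1)] The set $U_f[x]$ is $(\ep,3\si)$-small for every $x\in X$.
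\item[(P2)] Let $\diam A\le\ep$. Then $(K(v_f,\ep)\sm U_f)[A]$ has type $(k-1;r_p,s_p)$ for
every odd $p$, and $(K(v_f,\ep)\sm U_f^*)[A]$ has type $(k-1;r_p,s_p)$ for every even $p$.
\end{itemize}
\end{lem}

\begin{proof}
If $k=1$, take $r_p=s_p$, let $\ep$ correspond to $\si$ in the definition of the rank, and put
$U_f=K(v_f,\ep)$. Then (P1) holds, and the sets in (P2) are empty.

If $k\ge2$, let $r_p$ correspond to $s_p$ by Lemma~\ref{lem:remove}, and put $\ep=r_L/4$.
Since $G$ acts freely on $F$, it suffices to define $U_f$ for one frame in each orbit. Let $U^p$
be the $(r_p,s_p)$-small set given by Lemma~\ref{lem:remove} at $v_f$, and put
$$U_f=\bigcup_{p\text{ odd}}U^p\ \cup\bigcup_{p\text{ even}}(U^p)^*.$$
By Lemma~\ref{lem:chain}(ii) this set is $(\ep,3\si)$-small, which implies (P1). Property (P2) holds
because $U_f\supset U^p$ for odd $p$, and $U_f^*\supset U^p$ for even $p$.
\end{proof}

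\subsection{The new barrier}

We put $\mu=r_L/(4\be)$, and only now choose an integer $T\ge R$ so large that
\begin{equation}\label{eq:T}
 a^{1+2\de-T}\le\ep/6,\qquad a^{-T}\le\mu/6.
\end{equation}
Let $W^+$ be the set of pairs $(x,y)$ with the following property: for every integer $j\ge1$
with $(j+1)T\le|xy|$, there is a frame $f$ such that
\begin{equation}\label{eq:W}
 \bigl||xv_f|-jT\bigr|\le2\de\qquad\text{and}\qquad (x,y)\in D_f\sm U_f.
\end{equation}
Thus a geodesic from $x$ to $y$ has to avoid one of the patterns once in every $T$ steps.
We define $W=W^+\cup(W^+)^*$.

\begin{lem}\label{lem:barrier}
The set $W$ is a barrier.
\end{lem}

\begin{proof}
It is symmetric and invariant. Fix $o\in X$. For $j\ge1$, let $E_j$ be the set of $y$ such that
$|oy|\ge(j+1)T$ and no frame satisfies \eqref{eq:W} for $j$ and the pair $(o,y)$. Then
$X\sm W^+[o]=\bigcup_jE_j$. We show that
\begin{equation}\label{eq:Ej}
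 E_j\quad\text{is $(\ep a^{-jT-2\de},\,a^{-jT})$-small with respect to $\rho_o$.}
\end{equation}

Let $y_0,y_1,\dots$ be an $\ep a^{-jT-2\de}$-chain in $E_j$. Take $v$ on a geodesic from $o$ to $y_0$
with $|ov|=jT$, and let $f$ be the frame given by (F2) for $o,v,y_0$. By \eqref{eq:move}, our chain is
an $\ep$-chain for $\rho_{v_f}$. We prove by induction on $i$ that $\rho_v(y_0,y_i)\le c$ and
$y_i\in U_f[o]$. If $y_0,\dots,y_{i-1}\in U_f[o]$, then $\rho_{v_f}(y_0,y_i)\le3\si+\ep$ by (P1). So
$\rho_v(y_0,y_i)\le4\si a^{2\de}\le c$, which is trivially true for $i=0$ as well. Then
$(o,y_i)\in D_f$ by (F2), and $y_i\in E_j$ forces $(o,y_i)\in U_f$.

If $y_i\ne y_0$, it follows that $(y_0|y_i)_v\ge R$. Since $(o|y_0)_v=0$, this gives $(o|y_i)_v\le\de$, and
\eqref{eq:base} yields $(y_0|y_i)_o\ge jT$. Hence $\rho_o(y_0,y_i)\le a^{-jT}$. Applying this to all
subchains, we obtain \eqref{eq:Ej}.

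The ends of an edge of $X$ with an end in $E_j$ are at $\rho_o$-distance at most $a^{1-(j+1)T}$. By
\eqref{eq:T} and \eqref{eq:Ej}, Lemma~\ref{lem:chain}(i) applies to every finite edge path that avoids
$W[o]$. Such a path therefore has $\rho_o$-diameter at most $3a^{-T}<1/2$. On the other hand, if $o$ lies
on a geodesic between distinct vertices $x,y$, then $\rho_o(x,y)\ge1/2$ by \eqref{eq:visual}. The remaining
case $x=y=o$ is trivial, because $o\in W[o]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}

Fix $s>0$. Take an integer $t_0\ge0$ with $6a^{-t_0}\le s$, and put
$$t_i=t_0+i(T+1),\qquad i=1,\dots,T.$$
These numbers represent all residues modulo $T$. Below, $r\in(0,s]$ is sufficiently small in terms of
$t_T$ and the constants already chosen. None of the requirements on $r$ depends on $v$ or $A$.

Let $v\in X$, and let $A$ have $\rho_v$-diameter $\le r$. Denote by $P$ the set of pairs from $W$ that
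are within $\rho_v$-distance $r$ of a pair $(x_0,y_0)\in K(v,r)$ with $x_0\in A$. Let $A'$ and $Z$
be the projections of $P$ to the first and the second factor. With respect to $\rho_v$, we have
\begin{equation}\label{eq:reduce}
 \diam A'\le3r,\qquad K_{\cW\cup\{W\}}(v,r)[A]\sub B_r(Z).
\end{equation}
So our task is to color $Z$ with $k-1$ colors.

For $(x,y)\in P$ and $(x_0,y_0)$ as above, the products $(x|x_0)_v$ and $(y|y_0)_v$ are at least
$\min\{1/r,\log_a(1/2r)\}$. Hence $|vx|$ and $|vy|$ tend to infinity uniformly as $r\to0$,
and $(x|y)_v\le4\de$ for small $r$.

\medskip\noindent{\em Step 1: sorting by depth.}
Let $t\in\{t_1,\dots,t_T\}$. We say that $y$ is {\em attached to $(f,+)$ at depth $t$} if there is
$x$ with $(x,y)\in P$ such that
\begin{equation}\label{eq:depth}
 \bigl||xv_f|-|xv|-t\bigr|\le6\de
\end{equation}
and $(x,y)\in D_f\sm U_f$. Attachment to $(f,-)$ is defined in the same way, with the last condition
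replaced by $(y,x)\in D_f\sm U_f$. Let $Z_t$ be the set of all vertices attached to some $(f,\pm)$ at depth $t$. We claim that
\begin{equation}\label{eq:phases}
 Z=Z_{t_1}\cup\dots\cup Z_{t_T}.
\end{equation}
Let $(x,y)\in P$, and recall that $|xy|\ge|xv|+|vy|-8\de$. If $(x,y)\in W^+$, choose $t$ so that
$|xv|+t=jT$ for an integer $j$. If $(y,x)\in W^+$, choose $t$ so that $|xy|-|xv|-t=jT$. In both
cases $j\ge1$ and $(j+1)T\le|xy|$, because $|xv|$ and $|vy|$ are large. So the definition of $W^+$
supplies a frame $f$. In the first case \eqref{eq:depth} is immediate. In the second it follows from (F1) and
the identity $|xv_f|=|xy|-|yv_f|+2(x|y)_{v_f}$. This proves \eqref{eq:phases}.

\medskip\noindent{\em Step 2: one frame.}
Suppose that $y$ is attached to $(f,\pm)$ at depth $t$ by means of $x$, and write $u=v_f$. We have
$(x|y)_u\le2\de$, $(x|y)_v\le4\de$ and \eqref{eq:depth}. These give
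$$|yv|-|yu|=|xu|-|xv|+2(x|y)_v-2(x|y)_u\ge t-10\de,$$
as well as
$$|xu|+|yv|\le|xy|+t+14\de,\qquad |xv|+|yu|\le|xy|-t+10\de.$$
Using \eqref{eq:four} and $|uv|\ge|xu|-|xv|$, we conclude that
\begin{equation}\label{eq:position}
 \bigl||uv|-t\bigr|\le16\de,\qquad (v|y)_u\le16\de,\qquad (u|y)_v\ge t-16\de.
\end{equation}
Let $Z_t(f,\pm)$ be the set of vertices attached to $(f,\pm)$ at depth $t$. By \eqref{eq:position} and
\eqref{eq:base}--\eqref{eq:move}, on this set we have
$$\be^{-1}a^{-t}\rho_u\le\rho_v\le\be a^{-t}\rho_u.$$
The first of these inequalities holds on all of $X$.

For small $r$, the pair $(x,y)$ belongs to $K(u,\ep)$. Indeed, $(x|y)_u\le2\de$, the distances
$|ux|,|uy|$ are large, and each barrier of $\cW$ has a pair within $\rho_u$-distance $2r\be a^t$ of
$(x,y)$. Also, for small $r$ the $\rho_u$-diameter of $A'$ is at most $3r\be a^t\le\ep$. Thus $Z_t(f,+)$ lies in
$(K(u,\ep)\sm U_f)[A']$, and $Z_t(f,-)$ lies in $(K(u,\ep)\sm U_f^*)[A']$. By (P2), with respect to $\rho_v$,
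\begin{equation}\label{eq:oneframe}
 Z_t(f,\pm)\quad\text{has type}\quad\bigl(k-1;\ \be^{-1}r_pa^{-t},\ \be s_pa^{-t}\bigr)
\end{equation}
for every odd $p$ if the sign is $+$, and for every even $p$ if the sign is $-$.

\medskip\noindent{\em Step 3: one depth.}
Put $\tau=ca^{-t}/\be$. By $(C_n)$, the space $(X,\rho_v)$ is a union of $(\la\tau,\tau)$-small sets
$X_1,\dots,X_n$. Let $Q$ be a $\la\tau$-component of one of them. Suppose that $y,\tilde y\in Q$ are
attached at depth $t$ to frames $f,\tilde f$, and put $u=v_f$, $\tilde u=v_{\tilde f}$. Either $y=\tilde y$ or
$(y|\tilde y)_v\ge t$. By \eqref{eq:position} we get $(u|\tilde u)_v\ge t-18\de$, and so
$|u\tilde u|\le68\de$. The sets $A'\times Q$ and $Q\times A'$ have $\rho_u$-diameter at most $c$.
Hence, by (F3), for each sign there are at most $N$ frames $f$ such that $Z_t(f,\pm)$ meets $Q$.
For every $Q$ and each sign, number these frames by distinct integers from $\{1,\dots,N\}$.

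Now label the $L=2nN$ triples $(i,e,\pm)$, $1\le i\le n$, $1\le e\le N$, by the numbers $p=1,\dots,L$, using odd
labels for the sign $+$ and even labels for the sign $-$. If $p$ is the label of $(i,e,\pm)$, let $Z_t^p$ be
the union of the sets $Q\cap Z_t(f,\pm)$, where $Q$ runs over the components of $X_i$, and $f$ is the frame
number $e$ for $Q$ and this sign, if there is one. Then $Z_t=\bigcup_pZ_t^p$.

Points in different components of $X_i$ are more than $\la\tau\ge\be^{-1}r_pa^{-t}$ apart. So $Z_t^p$ has the
type stated in \eqref{eq:oneframe}. Since $\be s_{p+1}=\be^{-1}r_p/6$ and $3\be s_1\le1$,
Lemma~\ref{lem:chain}(ii) shows that
\begin{equation}\label{eq:onedepth}
 Z_t\quad\text{has type}\quad(k-1;\ \mu a^{-t},\ a^{-t}).
\end{equation}

\medskip\noindent{\em Step 4: all depths.}
By \eqref{eq:T}, we have $a^{-t_{i+1}}\le\mu a^{-t_i}/6$. We apply Lemma~\ref{lem:chain}(ii) once more, to
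\eqref{eq:phases} and \eqref{eq:onedepth}, and find that $Z$ has type
$(k-1;\mu a^{-t_T}/4,3a^{-t_1})$. If $r\le\mu a^{-t_T}/16$, then $B_r(Z)$ has type $(k-1;r,s)$ by
\eqref{eq:thick}. In view of \eqref{eq:reduce}, the family $\cW\cup\{W\}$ has rank $\le k-1$.
\qed

\section{Equivariant embeddings}\label{sect:proofs}

\subsection{Proof of Theorem~\ref{thm:general}}

By Lemma~\ref{lem:finite}, condition $(C_n)$ holds for some $n$. Under the additional assumptions, and if
$\cdim\di X$ is finite, it holds for $n=\cdim\di X+1$ by Lemma~\ref{lem:cdim}. The empty family of barriers then has
rank $\le n$. Applying Theorem~\ref{thm:step} $n$ times, we obtain barriers $W_1,\dots,W_n$ that form a family of
rank $\le0$. The group $G$ acts on the graphs $Y_{W_i}$, which are quasi-trees by Lemma~\ref{lem:quasitree}. The
diagonal map from $X$ to their product is equivariant, and it is a quasi-isometric embedding by
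Proposition~\ref{pro:embed}.
\qed

\subsection{Curve graphs and relatively hyperbolic groups}

\begin{proof}[Proof of Corollary~\ref{cor:curve}]
The action on the curve graph $X$ is cobounded, and it is tight by Lemma~\ref{lem:examples}(ii). The boundary is
infinite, and $\cdim\di X\le4g+p-4$ by Bestvina and Bromberg \cite{BB}. Now apply Theorem~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rel}]
The condition is necessary because the peripheral subgroups $P_1,\dots,P_l$ are finitely generated and undistorted. For the converse,
let $X$ be the coned-off Cayley graph, with distance $d_X$. Lemma~\ref{lem:examples}(iii) and Theorem~\ref{thm:general}
embed $X$ equivariantly into a finite product of quasi-trees. We treat the peripheral subgroups as in
\cite{MS} and \cite{HNY}.

For a left coset $Q$ of some $P_j$, let $\pi_Q$ be the closest point projection to $Q$ in the word metric, and put
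$d_Q(g)=\diam(\pi_Q(1)\cup\pi_Q(g))$. By \cite{Si}, see also \cite{MS}, the sets $\pi_Q(Q')$ satisfy the projection
axioms of \cite{BBF1}. Moreover, for every large $H$, the word length of $g$ is bounded above by an affine function of
\begin{equation}\label{eq:formula}
 d_X(1,g)+\sum_{Q:\ d_Q(g)\ge H}d_Q(g).
\end{equation}
Adding one-point factors, we can assume that each $P_j$ comes with the same number of quasi-trees
$Y_{j,1},\dots,Y_{j,m}$. Fix $i$. To a coset $Q$ of $P_j$ we associate the copy $Y_{Q,i}=Q\times_{P_j}Y_{j,i}$ of
$Y_{j,i}$, with the orbit map $Q\to Y_{Q,i}$. Let $d_{Q,i}(g)$ be the diameter of the image of
$\pi_Q(1)\cup\pi_Q(g)$. The orbit maps are equivariant and uniformly Lipschitz, so the images of the sets $\pi_Q(Q')$
again satisfy the axioms. By \cite[Theorems~A, B and 4.13]{BBF1}, the spaces $Y_{Q,i}$ assemble into a quasi-tree $C_i$ with
an action of $G$. Furthermore, the sum of the numbers $d_{Q,i}(g)$ that exceed a fixed threshold is bounded above by an affine
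function of the distance by which $g$ moves a base point of $C_i$.

The maps $Q\to\prod_iY_{Q,i}$ are uniform quasi-isometric embeddings. So for large $H$, each term $d_Q(g)$ in
\eqref{eq:formula} is at most a constant times some $d_{Q,i}(g)$ that exceeds the threshold. Thus the orbit map of $G$ into
$X\times C_1\times\dots\times C_m$, which is Lipschitz, is a quasi-isometric embedding.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The action of $G$ on its Cayley graph $X$ for a finite generating set is cobounded and tight, and $\di G$ has at least
two points. By \eqref{eq:BL}, we have $\cdim\di X+1=n$, so Theorem~\ref{thm:general} gives the quasi-trees
$Y_1,\dots,Y_n$. They have vertex set $G$ and are invariant under left translations, so they are Cayley graphs.

Conversely, the orbit map of a metrically proper isometric action on a product of $m$ quasi-trees is a coarse embedding
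into a space of asymptotic dimension at most $m$. Hence $m\ge\asdim G=n$ by \eqref{eq:BL}.
\qed

\begin{rem}
Some assumption on the action is necessary in Theorem~\ref{thm:general}. An isometry of a quasi-tree has bounded orbits or
positive translation length \cite{Ma2}. Hence no action containing a parabolic isometry, such as that of
$\operatorname{PSL}_2(\mathbb R)$ on the hyperbolic plane, admits an embedding of this kind. We do not know whether tightness
can be replaced by acylindricity for cobounded actions with $\cdim\di X<\infty$.
\end{rem}

\end{document}
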